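# Every Vote Counts: Scalable Byzantine Agreement with Optimal Resilience against an Adaptive Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an asynchronous algorithm for Byzantine agreement among $n$ players that tolerates any $t<n/3$ adaptive corruptions. Each player sends $\mathrm{poly}(\kappa)$ bits, where $\kappa\ge\log n$ is the security parameter. We also give a synchronous algorithm that tolerates any $t<n/2$ adaptive corruptions and sends $n\cdot\mathrm{poly}(\kappa)$ bits in total. Both thresholds are optimal. Earlier subquadratic algorithms for this adversary give up a constant fraction of the resilience. We assume a trusted setup of near-linear size and a random oracle, but neither private channels nor erasures.

Our main tool is a load-balanced algorithm that certifies an exact number of votes, even when the adversary corrupts the players who are counting them.

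## 1 Introduction

Random committees have brought the cost of Byzantine agreement down from quadratic to nearly linear, even against an adversary that chooses its victims during the execution. However, a sample only estimates the number of votes. These algorithms therefore tolerate a $1/3-\epsilon$ or $1/2-\epsilon$ fraction of bad players, and their committees grow to include everyone as $\epsilon$ shrinks.

The classical settings are $n=3t+1$ and $n=2t+1$, where progress may depend on the vote of every good player. Who can collect all of these votes, if any collector can be spotted and corrupted? Must everyone talk to everyone?

In this paper, we show that near-linear communication suffices at the optimal thresholds. We begin with the model and the problems.

**Model** Every pair of players shares an authenticated channel. The adversary sees all messages and may corrupt up to $t$ players at times of its choosing. It then learns their entire history and controls them. A player is *good* until it is corrupted and *bad* afterwards. It is *loyal* if it is never corrupted.

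In one atomic step, a player reads messages, tosses coins and sends messages. A message sent by a good player is delivered even if its sender is later corrupted. In the *asynchronous* model the adversary chooses all delays, and latency is measured in units of the longest delay of a good player's message. In each round of the *synchronous* model, the good players send first. The adversary then corrupts and sends, and all messages are delivered. We count the bits sent by good players.

Before inputs are known, a trusted dealer publishes one string and gives each player a private string. Everyone has access to a random oracle $H$. The adversary makes at most $Q\ge1$ oracle queries and sends at most $Q$ messages. It is otherwise unbounded.

**Byzantine Agreement** Each player has an input bit. All loyal players must output the same bit, and this bit must be the input of some loyal player.

**Certified Counting** Players vote at arbitrary times. Once all loyal players have voted, each must obtain a short certificate that anyone can check. No certificate may be accepted until $n-t$ players have voted or been corrupted.

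### 1.1 Our Results

Let $\kappa$ be an integer with $\log_2 n\le\kappa\le n/c$, where $c$ is a sufficiently large constant. Each theorem holds outside an error event of probability at most $Q2^{-\kappa}$. Expected latencies exclude that event.

**Theorem 1.** *For every $t<n/3$, Algorithm 3 solves asynchronous Byzantine agreement, and:*

1. *each player sends $O(\kappa^4\log n)$ bits;*
2. *all loyal players output and halt with expected latency $O(\log n)$.*

**Theorem 2.** *For every $t<n/2$, Algorithm 5 solves synchronous Byzantine agreement, and:*

1. *the players send $O(n\kappa^6\log n)$ bits in total;*
2. *all loyal players output within $O(\log n)$ expected rounds.*

**Theorem 3.** *For every $t<n/3$, Algorithms 1 and 2 solve asynchronous certified counting, and:*

1. *certificates have $O(\kappa)$ bits;*
2. *each player sends $O(\kappa^3\log n)$ bits;*
3. *the latency after the last loyal vote is $O(\log n)$.*

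In all three, the dealer's public string has $n\cdot\mathrm{poly}(\kappa)$ bits and each private string has $\mathrm{poly}(\kappa)$ bits. Taking $\kappa=\lceil\log^2 n\rceil$ gives total communication $\tilde O(n)$, with negligible error against polynomial adversaries.

## 2 Related Work

Byzantine agreement goes back to Pease, Shostak and Lamport [19]. Dolev and Reischuk [13] showed that deterministic algorithms need $\Omega(t^2)$ messages. With a trusted setup, quadratic cost is achievable for $t<n/3$ in asynchrony [9] and for $t<n/2$ in synchrony [18]. Recent algorithms adapt to the actual number of faults [15], but remain quadratic when that number is linear.

King and Saia [17] first obtained subquadratic cost against an adaptive adversary, using synchrony, private channels and $t\le(1/3-\epsilon)n$. Chen and Micali [10] used secret committees whose members speak only once. Abraham et al. [2] reached $t\le(1/2-\epsilon)n$ in synchrony without erasures, and Rambaud [21] weakened the setup. In asynchrony, Cohen, Keidar and Spiegelman [11] handle $n\approx4.5t$ against a restricted scheduler. Blum, Katz, Liu-Zhang and Loss [6] handle $t<(1-\epsilon)n/3$ with a trusted dealer.

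The results of [2] and [6] are the closest to ours. To our knowledge, no $o(n^2)$ algorithm was known at either optimal threshold against an adaptive adversary that sees the traffic. Section 7 compares the assumptions.

**Counting and Aggregation** The use of small groups as virtual players is due to Bracha [8]. Dani, King, Movahedi and Saia [12] assign such a group, or *quorum*, to each gate of a circuit, a technique that we use. They also solve asynchronous threshold counting, and apply it against a static adversary controlling less than an eighth of the players. Boyle, Cohen and Goel [7] aggregate certified counts up a tree, again for static corruptions. Avarikioti et al. [5] point out that an adaptive adversary can censor votes by corrupting the root of their aggregation tree. The connection between sorting networks and asynchronous counting appears in [4].

**Other Ingredients** Our certificates are Yao's computational secret sharing scheme (see [23]), applied to a sorting network. Our beacon combines secret share holders, as in [6], with share authentication in the style of [20]. The asynchronous voting rules adapt the justified votes of [9] and the binding property of [1]. Forwarding along expanders follows [18, 22].

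## 3 Preliminaries

Let $\lambda=c\kappa$, with $c$ even, so that $\lambda\le n$. We call a probability *negligible* if it is at most $Qn^{O(1)}2^{-\Omega(\lambda)}$, with constants independent of $c$. We exclude $n^{O(1)}$ such events, so for large $c$ their union has probability at most $Q2^{-\kappa-1}$.

Messages and oracle queries are tagged with their instance and purpose. Depending on the tag, $H$ returns a $\lambda$-bit string, a player or a permutation. Valid messages have $O(\lambda)$ bits, and invalid ones are ignored.

**Sorting Networks** A comparator maps two bits to their OR and their AND. There is a network of $O(n\log n)$ comparators and depth $O(\log n)$ whose $j$th output is 1 exactly when at least $j$ inputs are 1 [3]. We call it the *plain* network.

For the *capped* network, split the inputs into $m=\lfloor n/\lambda\rfloor$ *blocks* of sizes $\ell$ or $\ell+1$, where $\lambda\le\ell<2\lambda$. Sort each block $B$ and keep its first $\lfloor3|B|/4\rfloor$ outputs. Discard the others, replace them with constant-0 wires, and sort the resulting $n$ wires.

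In either network, the *count* of a set $S$ of inputs is the number of outputs equal to 1 when exactly the inputs in $S$ are 1. We say that $S$ *fits* if its count is $|S|$. In the plain network every set fits.

**Expanders** There is a constant $d$ such that for every $N$ there is a $d$-regular multigraph $G_N$ on $N$ vertices, with loops allowed, satisfying

$$\bigl|e(S,T)-d|S||T|/N\bigr|\le 0.01\,d\sqrt{|S||T|}\tag{1}$$

for all vertex sets $S,T$. Here $e(S,T)$ counts directed edges from $S$ to $T$. This is the expander mixing lemma for a constant power of an expander [16].

**Pushes** To *push* a message is to send it to a fresh, uniformly random player. Once good players have made $n\lambda/10$ pushes of a given type, every player has been sent one, except with probability $ne^{-\lambda/10}$.

## 4 Technical Overview

**Counting with Quorums** Each vote is a key, and the keys travel through a sorting network. The key of output $j$ can be computed only from $j$ votes, so safety does not depend on who does the computing. Each comparator is run by a quorum, and one good member is enough to run it. A completely corrupted quorum destroys at most two votes.

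**Paying for Lost Votes** At optimal resilience, it seems that we cannot lose even one vote. We arrange that the adversary creates spare votes whenever it destroys a quorum. Each voter leaves copies of its vote with a few neighbors, and the quorums stay secret until $n/10$ players have voted. Every quorum then contains many of these early voters. Corrupting them uses up the adversary's budget without removing most of their votes. We show that destroying $f$ quorums leaves at least $n-t+7f$ votes in the hands of good players.

**Announcing** When $n=2t+1$, two sets of $t+1$ voters may have no good player in common. We therefore need to certify that a message has reached everyone. Players sign that they have flooded the message, and we count the signatures with the capped network. A block that is corrupted to stop the flood wastes a quarter of its signatures. The adversary must make these up with good signers, and there are then too many floods to stop.

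## 5 Our Algorithms

### 5.1 Counting

A *counter* consists of a network, a threshold $\tau$, and a bijection between players and input wires. By default, player $p$ owns wire $p$. The dealer draws a $\lambda$-bit key $K_w$ for each wire $w$ and gives each player its input key. It also draws a bit, the counter's *coin*. It publishes:

- for every wire $w$, the test value $H(w,0,K_w)$;
- for every comparator with inputs $a,b$, OR output $u$ and AND output $v$, the strings
$$K_u\oplus H(a,1,K_a),\qquad K_u\oplus H(b,1,K_b),\qquad K_v\oplus H(a,2,K_a)\oplus H(b,2,K_b);$$
- for every output wire $w$ of index at least $\tau$, the coin masked by the first bit of $H(w,3,K_w)$.

A *certificate* is an output index of at least $\tau$ together with its key. Anyone can test a certificate and read the coin from it. A player is *counted* once it has sent its input key or been corrupted. The counter is *open* once the counted players have count at least $\tau$.

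A *ballot* has $O(1)$ counters on the same network and $O(1)$ *kinds* of *items*. An item consists of $O(1)$ certificates, so its validity can be checked. The certificates of each of the ballot's counters form one kind. A *vote* consists of the voter's input keys for some of the counters, and possibly an item.

A *seed* $\sigma$ defines one quorum for each comparator and $n$ further quorums $R_1,\dots,R_n$, called *relays*. Each quorum has $\lambda$ seats, and seat $i$ of quorum $z$ belongs to player $H(\sigma,z,i)$. Output wire $j$ ends at $R_j$. Sending to a quorum means sending to all its members.

> **Algorithm 1: Count**
>
> 1. To vote, player $p$ sends its vote to itself and to its neighbors in $G_n$.
>
> A player performs the remaining steps once it knows $\sigma$, storing messages until then.
>
> 2. If you are $p$ or a neighbor of $p$, forward each of $p$'s input keys received from $p$ to the quorum where its wire ends. Forward to $R_p$ the first valid item of each kind received from $p$.
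> 3. In each comparator seat, when you can first compute an output key, send it to the quorum where its wire ends, if any.
> 4. In each seat of $R_j$, on first receiving a valid item of some kind, send it to $R_{j'}$ for every neighbor $j'$ of $j$ in $G_n$. Also push it $\lambda$ times.

By a Chernoff bound, each player has $O(\lambda\log n)$ seats, except with negligible probability. It therefore sends $O(\lambda^3\log n)$ bits per ballot and seed.

### 5.2 Asynchronous Agreement

Here all networks are plain. Each ballot obtains its seed from its own beacon, which a player starts in the step in which it votes. We identify the players with distinct nonzero elements of $\mathbb F=GF(2^\lambda)$.

> **Algorithm 2: Beacon**
>
> *Setup.* The dealer draws $\sigma\in\mathbb F$. For each player $q$, it draws $a_q\in\mathbb F$, a polynomial $g_q$ of degree at most $2\lambda$, and a polynomial $F_q$ of degree less than $\lambda/2$ with $F_q(0)=\sigma$, all uniformly. It gives $a_q$ and $g_q$ to $q$. Independently, with probability $\lambda/n$, each player $p$ secretly becomes a *trustee* of $q$ and receives the pair $(F_q(p),\,a_qF_q(p)+g_q(p))$.
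>
> 1. To start the beacon, send each of your pairs to its player $q$.
> 2. Player $q$ accepts $(y,z)$ from $p$ if $z=a_qy+g_q(p)$. After accepting from $\lambda/2$ players, it interpolates $\sigma$.

A *poll* is a ballot with four counters of threshold $n-t$. There is one for each of the *values* $0,1,\bot$, and one named $*$. The poll specifies which items are *evidence* for each value, and the evidence for each value is a kind. A player votes once, for any value for which it holds evidence. Its vote contains that evidence and its keys for the value and for $*$. It *finishes* when it holds a $*$-certificate and either

- a certificate and evidence for the same value, or
- evidence for two different values.

> **Algorithm 3: Asynchronous Agreement**
>
> 1. Vote for your input in a ballot with one counter of threshold $t+1$ for each bit. A certificate for $b$ is a *justification* $J_1(b)$. Wait for a justification.
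> 2. For $r=1,\dots,\kappa+2$, take part in three polls in order.
>    - *Poll 1.* Evidence for a bit $b$ is $J_r(b)$. There is no evidence for $\bot$.
>    - *Poll 2.* Evidence for $b$ is a Poll 1 certificate for $b$. Evidence for $\bot$ is a pair $J_r(0),J_r(1)$.
>    - *Poll 3.* Evidence for $b$ is a Poll 2 certificate for $b$. Evidence for $\bot$ is as in Poll 2.
>
>    A justification $J_{r+1}(b)$ is either a Poll 2 certificate for $b$, or a Poll 3 certificate for $\bot$ together with a Poll 2 $*$-certificate whose coin is $b$.
> 3. In parallel, on first holding any Poll 3 certificate for a bit $b$, output $b$, push the certificate $\lambda$ times, and start a separate *exit* beacon. Halt once you have output and learned the exit seed. Until then, continue all other duties.

### 5.3 Synchronous Agreement

Here all thresholds are $t+1$, and each ballot has one counter. Seeds come from a *lottery*. The dealer draws $\lambda$ seeds of $\lambda$ bits, publishes their hashes, and gives each seed to an independent uniform player. In a designated round, the owners send their seeds to everyone.

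The procedure **Sync-Count** has a voting round, followed by its own lottery. Steps 2–4 of Algorithm 1 then run separately for each valid seed, for a sufficiently large $O(\log n)$ number of rounds.

> **Algorithm 4: Announce** (for one kind of item)
>
> The *holders* are the players that have such an item at the start. Repeat the following four times, with independent setups.
>
> 1. Run a lottery. Each of its seeds $s$ has a capped counter, in which players are assigned to wires, and hence to blocks, by the permutation $\pi_s=H(s)$. The dealer gives player $p$ its key masked by $H(s,p)$.
> 2. Run Sync-Count on all $\lambda$ counters in parallel. Every holder that received $s$ votes in the counter of $s$, attaching $s$.
> 3. In the round in which it votes, the holder also *floods* the pair ($s$, item). That is, it sends the pair to all players in the blocks adjacent to its own in $G_m$, and pushes it $\lambda^2$ times. During the Sync-Count, every other player does the same on first receiving a valid pair for $s$.
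>
> A certificate of any of these counters is a *receipt* for the kind.

> **Algorithm 5: Synchronous Agreement**
>
> Let $x$ be your input. Repeat $\kappa+2$ times, with new plain counters $\alpha_0,\alpha_1,\beta_0,\beta_1,\gamma$. Steps 1–4 run in parallel for $b=0,1$.
>
> 1. Run Sync-Count on $\alpha_b$, voting if $x=b$.
> 2. Announce the certificates of $\alpha_b$.
> 3. Run Sync-Count on $\beta_b$, voting if you ended Step 2 with a receipt for $\alpha_b$ and no certificate of $\alpha_{1-b}$.
> 4. Announce the certificates of $\beta_b$. If you end with a receipt for $\beta_b$ and have not yet output, output $b$.
> 5. Run Sync-Count on $\gamma$, with everyone voting. If you hold a certificate of some $\beta_b$, set $x=b$. Otherwise set $x$ to the coin of $\gamma$.

## 6 Proofs

All probabilistic lemmas below hold except with negligible probability.

### 6.1 Counting

**Lemma 1.** *Good players accept only true keys, and accept certificates only of open counters. Moreover, the execution can be coupled with one in which each coin is tossed at the moment its counter opens.*

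*Proof.* Evaluate each network on its currently counted players, so that wire values only change from 0 to 1. Every published string of a counter involves an oracle value that occurs in no other published string. These strings are therefore uniform and independent of the keys and coins.

Consider the following simulation. Publish uniform strings. Draw $K_w$ when $w$ becomes 1, and draw the coin when the counter opens. On drawing $K_w$, define the values $H(w,i,K_w)$ to agree with the published strings, choosing any unconstrained value uniformly.

This is always possible. If an input of a comparator is 1, so is its OR output. The AND string imposes a constraint only when both inputs are 1, and then the AND output is 1. If an output of index at least $\tau$ is 1, the counter is open. Draw the remaining keys and coins at the end.

The real and simulated executions can be coupled until someone queries $(w,i,K_w)$ while $w$ is 0. In the simulation, $K_w$ is drawn after such a query, so each query has probability $2^{-\lambda}$ of being one. A false key matches its test value with probability $2^{-\lambda}$. There are at most $Qn^{O(1)}$ queries, and a good player tests every key before accepting it. ∎

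**Lemma 2.** *Every $V\subseteq[n]$ with $|V|\ge n/10$ has a subset $V^*$ of size at least $0.03n$ with the following property. For every $C$ with $|C|\le n/2$, at least half of the players in $C\cap V^*$ have a neighbor in $G_n$ outside $C$.*

*Proof.* By (1), $e(V,V)\ge0.09d|V|$. Repeatedly delete a vertex with fewer than $0.04d$ edges into the remaining set. Each deletion removes fewer than $0.08d$ directed edges, so a nonempty set $V^*$ remains. Since $e(V^*,V^*)\ge0.04d|V^*|$, inequality (1) gives $|V^*|\ge0.03n$.

Let $K=C\cap V^*$, and let $Z$ consist of the members of $K$ with all neighbors in $C$. Then
$$d|Z|=e(Z,C)\le d|Z|/2+0.01d\sqrt{|Z|n/2},$$
so $|Z|\le0.0002n$. This suffices if $|K|\ge0.0004n$. Otherwise, since every edge from $Z$ into $V^*$ ends in $K$,
$$0.04d|Z|\le e(Z,K)\le0.0004d|Z|+0.01d|K|,$$
and again $|Z|\le|K|/2$. ∎

**Lemma 3.** *Let $S,D$ be disjoint vertex sets of $G_N$ with $|D|\le0.6N$ and $|S|>|D|/8$. Then at least $0.3N$ vertices lie within distance $1+\log_2N$ of $S$ in $G_N-D$.*

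*Proof.* Let $S_i$ be the ball of radius $i$ around $S$ in $G_N-D$, and let $T$ be its neighborhood in $G_N$. Since $e(S_i,T)=d|S_i|$, inequality (1) gives $|T|>0.9N$ or $|T|\ge100|S_i|$. As $S_{i+1}\supseteq T\setminus D$, either $|S_{i+1}|\ge0.3N$ or $|S_{i+1}|\ge92|S_i|$. ∎

The next lemma is the heart of both algorithms.

**Lemma 4.** *Let $V$ be a set of at least $n/10$ players who voted while good, determined before the quorums of $\sigma$ are queried. Then the following holds simultaneously for all sets $C$ with $|C|\le t<n/2$.*

*Suppose the players outside $C$ follow Algorithm 1 and know $\sigma$ by time $T$, and that they and the members of $V$ have voted by then. There are an integer $0\le f\le|C\cap V|/14$ and a set $A$ with*
$$[n]\setminus C\ \subseteq\ A\ \subseteq\ ([n]\setminus C)\cup V,\qquad |A|\ge n-t+7f,$$
*such that by time $T+O(\log n)$ every player receives:*

*(a) a certificate of each counter for which a fitting set of at least $\tau+3f$ members of $A$ sent keys in their votes;*

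*(b) an item of each kind that at least $2f+1$ members of $A$ included in their votes.*

*Proof.* Fix $V^*$ as in Lemma 2. The seats are uniform and independent of $V^*$. Call a quorum *dead* if all its members lie in $C$, and *live* otherwise. Let $f$ be the number of dead quorums, and let $k=|C\cap V^*|$.

We first show that $f\le k/14$ for every $C$. A violation gives $j=\lfloor k/14\rfloor+1$ dead quorums, where $k<14j$. Fix $j\ge1$, and let $W=O(n\log n)$ be the number of quorums.

- Suppose $k\le0.01n$. There are at most $(n+1)^{14j}$ choices of $C\cap V^*$, and a dead quorum avoids the at least $0.02n$ other members of $V^*$. Such a violation has probability at most $((n+1)^{14}\,W\,0.98^{\lambda})^j$.
- Suppose $k>0.01n$. Then $n<1400j$, so there are at most $2^{1400j}$ choices of $C$. Such a violation has probability at most $(2^{1400}\,W\,2^{-\lambda})^j$.

The sum of these bounds over $j$ is negligible.

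Let $A$ consist of the players outside $C$, together with the members of $C\cap V^*$ that have a neighbor outside $C$. By Lemma 2, $|A|\ge n-t+k/2\ge n-t+7f$. The vote of each member of $A$ reaches a player outside $C$, who performs Step 2 for it.

For (a), let $S$ be the fitting set, and call its input wires *active*. At a live comparator, call the OR output active if some input is active, and the AND output active if both are. A dead comparator has no active outputs. Active wires have value 1 under $S$, so none is discarded. By induction on depth, the key of each active wire reaches the quorum at its end by time $T+O(\log n)$.

A live comparator has as many active outputs as active inputs. A dead comparator absorbs at most two active wires, and a dead relay at most one. Hence at least $\tau+f$ active outputs end at live relays. At least $f+1$ of these have index at least $\tau$, so at least $f+1$ live relays receive a certificate. For (b), the items are sent to $2f+1$ distinct relays, of which again at least $f+1$ are live.

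In both cases, apply Lemma 3 with $D$ the set of dead relays, noting that $|D|\le f\le n/28$. Within $O(\log n)$ further time, $0.3n$ live relays each make at least $\lambda$ pushes. These reach every player. ∎

### 6.2 Asynchronous Agreement

**Lemma 5.** *Let $t<n/3$. No good player learns a beacon's seed, and nobody queries it, until $\lceil n/10\rceil$ players have started the beacon while good. If all loyal players start it by time $T$, all of them learn the correct seed by time $T+1$. Each player sends $O(\lambda^2)$ bits.*

*Proof.* Call a player *exposed* once it starts the beacon or is corrupted. Whether $p$ is a trustee of $q$ has no effect before $p$ is exposed, so we may toss that coin upon exposure. Chernoff bounds give the following for every $q$:

1. $q$ has at most $2\lambda$ trustees, and is a trustee of at most $2\lambda$ players.
2. Fewer than $\lambda/2$ trustees of $q$ are among the first $\lfloor0.45n\rfloor$ exposed players.
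3. If $\lceil2n/3\rceil$ players start while good, the first $\lceil2n/3\rceil$ to do so include at least $\lambda/2$ trustees of $q$.

We claim that a good player $q$ accepts only pairs dealt to their senders. Consider the execution in which all other pairs are rejected. The values of $g_q$ are $(2\lambda+1)$-wise independent. Thus, while $q$ is good, the adversary's view is independent of $a_q$, and the correct tag for any non-trustee is uniform. Each forged pair therefore satisfies the test with probability at most $2^{-\lambda}$, and a union bound proves the claim.

Up to and including the $\lceil n/10\rceil$th good start, at most $t+\lceil n/10\rceil\le0.45n$ players are exposed. By property 2, nobody can interpolate before then, and the exposed pairs are independent of $\sigma$. Each query thus hits $\sigma$ with probability $2^{-\lambda}$. Property 3 gives delivery, and property 1 gives the cost. ∎

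Consequently, Lemma 4 applies to every asynchronous ballot in which all loyal players vote. We take $V$ to be the first $\lceil n/10\rceil$ players to vote while good, and $C$ to be the players that are ever corrupted.

*Proof of Theorem 3.* Use one plain counter with $\tau=n-t$. Lemma 1 gives soundness, and Lemma 4(a) gives delivery and latency. The cost follows from Section 5.1 and Lemma 5. ∎

*Proof of Theorem 1.* Every open counter has a loyal voter. Also, any two sets of $n-t$ players share a loyal player. Hence at most one of the three value counters of a poll ever opens.

*Progress.* Suppose for now that nobody halts. In Step 1, the set $A$ of Lemma 4 has at least $2t+1+7f$ members. Some bit has at least $t+1+3f$ of their votes, so everyone receives a justification.

In a poll, everyone receives a $*$-certificate. If two values each have $2f+1$ votes in $A$, everyone receives evidence for both. Otherwise one value has at least $|A|-4f\ge n-t+3f$ votes, and everyone receives its certificate and its evidence. So all loyal players finish within $O(\log n)$ time of the last loyal vote.

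A player that finishes can always continue. After Poll 1, it has a certificate for a bit or evidence for $\bot$. The same holds after Poll 2, since that poll cannot have evidence for both bits. After Poll 3, it has evidence for a bit or a certificate for $\bot$, and either yields a justification.

*Safety.* Call iteration $r$ *settled on $b$* if no good player ever accepts $J_r(1-b)$. In such an iteration, no good player holds evidence for any value other than $b$, in each poll in turn. Every good player that finishes it therefore holds a Poll 3 certificate for $b$, and iteration $r+1$ is also settled on $b$. If all loyal inputs are $b$, then iteration 1 is settled on $b$. This gives validity.

Now take the least $r$ in which the Poll 3 counter of a bit $b$ ever opens. Its loyal voter holds a Poll 2 certificate for $b$. So the Poll 2 counter of $1-b$ never opens, and neither do the Poll 3 counters of $1-b$ and $\bot$. Thus iteration $r+1$ is settled on $b$, and all outputs equal $b$.

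*Termination.* Consider the moment when the $*$-counter of Poll 2 in iteration $r$ opens. Let $b^*$ be the bit whose Poll 1 counter is then open, or 0 if there is none. Suppose the Poll 2 counter of a bit $b$ ever opens. Its counted players include a loyal player who was counted for $*$ at that moment. This player had voted for $b$, holding a Poll 1 certificate, so $b=b^*$.

By Lemma 1, the coin of this $*$-counter equals $b^*$ with probability $1/2$, given the past. In that case iteration $r+1$ is settled on $b^*$. These moments occur in the order of the iterations. So the expected number of iterations until a decision is $O(1)$, and the first $\kappa+1$ coins all fail with probability at most $2^{-\kappa-1}$.

Once all loyal players output, they learn the exit seed and halt. If some good player halts earlier, then by Lemma 5 at least $n\lambda/10$ pushes of decision certificates have been made. All loyal players then output and halt within two more time units.

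Finally, there are $O(\kappa)$ ballots and beacons, which gives the communication bound. ∎

### 6.3 Synchronous Agreement

Call a lottery seed *fresh* if its owner is good at the start of the lottery round.

**Lemma 6.** *Every lottery has a fresh seed. No player or adversary queries a fresh seed before the lottery round, and no false seed is accepted.*

*Proof.* Fix all randomness except the $\lambda$ owners. Before the lottery round, ownership affects the execution only when an owner is corrupted. If all owners are corrupted by then, their positions in the order of corruption determine their identities, by replaying the execution. This accounts for at most $t^\lambda$ of the $n^\lambda$ choices of owners, a fraction below $2^{-\lambda}$.

Until the lottery round, a fresh seed affects the adversary's view only through oracle values. Each query hits that seed, or gives a false preimage of its hash, with probability $O(2^{-\lambda})$. ∎

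It follows that if all loyal players vote in a Sync-Count on a plain counter, then every player receives a certificate. Indeed, apply Lemma 4(a) to a fresh seed, with $V$ the players who voted while good and $C$ the players ever corrupted. Then $|A|\ge t+1+7f$.

**Lemma 7.** *At the end of Announce:*

*(a) if all players good at the start were holders, then every player has received a receipt;*

*(b) if some good player holds a receipt, then every player has received an item of the announced kind.*

*Proof.* (a) Some repetition contains at most $t/4<n/8$ corruptions. For each repetition, let $V_0$ be the players good at its start, and let $V_1$ be the first $\min\{|V_0|,\lfloor0.7n\rfloor\}$ of them. Let $s$ be a fresh seed of its first lottery.

Until $s$ is queried, the masked keys reveal nothing about $\pi_s$, so $\pi_s$ is independent of $V_1$. By Hoeffding's bound for sampling without replacement, $V_1$ occupies at most three quarters of each block. Thus every subset of $V_1$ fits.

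Now take the repetition with few corruptions, and apply Lemma 4 to the counter of $s$ and a fresh seed of its Sync-Count. Let $V\subseteq V_0$ be the players who voted while good, and let $C$ be the players bad at the end of the repetition. Then $f\le n/112$. If $V_1=V_0$, then $A$ fits and has at least $t+1+7f$ members. Otherwise $V_1\setminus C$ is a fitting subset of $A$, of size at least
$$0.7n-1-n/8\ \ge\ t+1+3n/112 .$$
In both cases Lemma 4(a) applies.

(b) Let $C$ be the players bad at the end of Announce. By Lemma 1, the counter of some seed $s$ is open. Let $D$ be the set of its blocks that lie inside $C$, and let $h$ be the number of its voters outside $C$. Each block in $D$ loses at least $\ell/4$ to the cap, so
$$t+1\ \le\ |C|+h-\ell|D|/4 .$$
Hence $h>\ell|D|/4$, and these voters occupy more than $|D|/8$ blocks, none of them in $D$. Also $|D|\le t/\ell<m(\ell+1)/(2\ell)\le0.6m$.

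Each of these voters started a flood, and each block outside $D$ has a good member that continues it. By Lemma 3, good players in $0.3m$ blocks flood within $O(\log n)$ rounds. They make at least $0.3m\lambda^2\ge n\lambda/10$ pushes, which reach every player. ∎

*Proof of Theorem 2.* Consider one iteration. If a good player votes in $\beta_b$, it holds a receipt for $\alpha_b$. By Lemma 7(b), every good player then holds a certificate of $\alpha_b$, so none votes in $\beta_{1-b}$. Thus, by the end of Step 3, a bit $b^*$ is determined such that $\beta_{1-b^*}$ never opens.

Suppose all loyal players start the iteration with $x=b$. Then $\alpha_{1-b}$ never opens, and everyone receives a certificate of $\alpha_b$. By Lemma 7(a), everyone receives a receipt, so all good players vote in $\beta_b$. In the same way they all receive a certificate and a receipt for $\beta_b$. They output $b$, if they have not yet output, and keep $x=b$. This gives validity.

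Take the first iteration in which a good player outputs some bit $b$. By Lemma 7(b), everyone holds a certificate of $\beta_b$. So $b=b^*$, and all good players end the iteration with $x=b$. By the previous paragraph, all later outputs also equal $b$.

The counter $\gamma$ cannot open before Step 5, and everyone receives its certificate. By Lemma 1, its coin equals $b^*$ with probability $1/2$, given the past. In that case all good players set $x=b^*$ and output by the end of the next iteration. The bounds on latency and error follow as in Theorem 1.

An iteration has $O(\lambda)$ Sync-Counts. Each has $\lambda$ seeds and costs $O(n\lambda^3\log n)$ bits per seed. This dominates the lotteries and floods, so the total is $O(n\kappa^6\log n)$. ∎

## 7 Some Remarks

Two of our assumptions are forced in some form. If the adversary can delete messages already sent by a player it has just corrupted, then $\Omega(t^2)$ messages are necessary [2]. Subquadratic asynchronous agreement against an adaptive adversary also requires some setup [6]. Both bounds are revisited in [14].

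We do not claim that our particular setup, or the random oracle, is necessary. The algorithms of [2, 6] have constant expected latency and support many executions after one setup. Our setup serves a single execution, so $k$ executions need $k$ copies. In exchange we obtain optimal resilience and, in asynchrony, an algorithm in which no player ever sends to everyone.

Theorem 2 also gives broadcast of a bit for every $t<n/2$ at the same cost. The sender sends its bit to all players, who then run Algorithm 5.

## 8 Conclusion

We have shown that, given a trusted setup and a random oracle, optimal resilience against an adaptive adversary is compatible with near-linear communication. This holds in both synchronous and asynchronous networks.

Several questions remain. Can the dealer be replaced by a reusable public-key infrastructure? Can the random oracle be removed? Finally, is constant expected latency possible at the optimal thresholds with near-linear communication?
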